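# Torsion explosion in fixed rank: tilting modules and vector bundles on the projective line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andersen conjectured that the tilting characters of $SL_n$ in characteristic $p$ are given by Kazhdan–Lusztig polynomials for weights of height less than $p^2$. We prove that, for every $n$ and every prime $p>n$, this formula fails at height $O(p^{1+C/n}\log^4p)$, with absolute constants. So for each $\varepsilon>0$ there is a single group for which it fails below $p^{1+\varepsilon}$ for all large $p$. It follows that James's conjecture fails for every large prime among partitions with a bounded number of rows; six rows suffice. It also follows that torsion primes in a fixed affine flag variety can outgrow any prescribed power of the dimension. The proof computes Euler numbers on Quot schemes of $\mathbb P^1$.

## 1. Introduction

Hazi, Martin and Parker [HMP] determined the tilting modules of the blob algebra in characteristic $0$. They conjectured a Kazhdan–Lusztig formula of type $\tilde A_{n-1}$ in level $n$. They also asked what happens in characteristic $p$, pointing to $SL_n$ and to a possible Ringel duality for Soergel bimodules. Behind this lies a basic question: for a fixed affine Weyl group and a large prime $p$, how far out do the characteristic $0$ formulas for tilting modules remain true?

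Let $p>n\ge2$, and let $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ be a dominant weight of $SL_n$. Let $T(\lambda)$ be the indecomposable tilting module over $\Bbbk=\overline{\mathbb F}_p$. Let $T_q(\lambda)$ be its analogue for the quantum group at a primitive complex $p$-th root of unity. Call $\lambda$ **exceptional** if $\operatorname{ch}T(\lambda)\ne\operatorname{ch}T_q(\lambda)$. Put
$$\operatorname{ht}\lambda=\lambda_1-\lambda_n+n-1,\qquad \tau_n(p)=\min\{\operatorname{ht}\lambda:\lambda\text{ exceptional}\}.$$
Andersen's conjecture ([An]; see [RW, §1.4]) says that $\tau_n(p)\ge p^2$. James's conjecture [Ja] says that, for $r<p^2$, the decomposition numbers of $\Bbbk\mathfrak S_r$ equal those of the complex Hecke algebra at a primitive $p$-th root of unity.

### Previous results

- For fixed $n$, one has $\tau_n(p)/p\to\infty$ as $p\to\infty$. This follows from the tilting character formula [RW, AMRW].
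- Williamson [Wi] disproved both conjectures by finding torsion primes exponential in the rank. His rank tends to infinity with $p$, so the case of a fixed group and large $p$ remained open [RW, §1.4].
- Speyer, and then Mathas, found small counterexamples to James's conjecture by computer, including one in $\mathfrak S_{44}$ with $p=7$ [Sp].
- Elias and Hazi [EH] report that Speyer and Williamson have announced explicit counterexamples to Andersen's conjecture, which appear to have "no arithmetic component". I have not seen that work, and claim no priority for the bare failure of the conjecture at large $p$.

I know of no earlier result giving $\tau_n(p)=o(p^2)$ for a fixed $n$, even along a sequence of primes.

### New results

**Theorem A.** *There is an absolute constant $C$ such that, for every $n\ge2$ and every prime $p>n$,*
$$\tau_n(p)\le C\,p^{\,1+C/n}(\log p)^4 .$$

Since $\tau_n(p)/p\to\infty$, the limiting exponent $1$ is optimal. Andersen's conjecture therefore cannot be repaired by taking $p$ large and replacing $p^2$ by $p^{1+\varepsilon}$, for any $\varepsilon>0$ independent of $n$. The exponent drops below $2$ already for $SL_6$.

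**Theorem B.** *Let $p\ge7$, and let $u,u'\ge2$ satisfy $uu'\equiv1\pmod p$. Then the $SL_6$-weight*
$$\lambda=\bigl(p(u+u'+6)-10,\ b,\ b,\ b,\ b,\ 0\bigr),\qquad b=p(u'+3)-5,$$
*is exceptional. In particular $\tau_6(p)\le p^{7/4+o(1)}$.*

**Corollary C.** *For every prime $p\ge53$, James's conjecture fails at a pair of partitions with at most six rows. For every $\varepsilon>0$ there is an $n$ such that, for all large $p$, it fails at a pair of partitions with at most $n$ rows and size at most $p^{1+\varepsilon}$.*

**Corollary D.** *Every prime $p>n$ occurs as torsion in the stalks or costalks of the integral intersection complex of some Schubert variety of dimension at most $Cn^2p^{C/n}(\log p)^4$ in the affine flag variety of $SL_n$.*

Section 7 draws the consequences for the formula of [HMP].

### Method

We do not resolve Schubert varieties. Instead we use smooth stacks that are proper over the stack of vector bundles on $\mathbb P^1$. Their direct images are constructible along the *opposite* Schubert stratification, and the relevant fibres are smooth. Pairing these direct images with mixed tilting sheaves gives a rank formula (§3). The resulting Euler numbers are entries of products of $2\times2$ matrices (§4), which we then make divisible by $p$ (§5).

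Several ideas are borrowed. Euler classes as intersection forms come from [JMW], and matrix semigroups as a source of torsion from [Wi] and its appendix. Opposite stratifications are used in Yun's geometric Ringel duality [Yu], and for finite flag varieties in [DL, BH]. The two-stage growth argument of §5 follows the pattern of [BG].

## 2. Results used from the literature

Let $\widetilde W=\mathbb Z^n\rtimes\mathfrak S_n$, acting on weights by the $p$-dilated dot action with $\rho=(n-1,\dots,0)$. Let ${}^fW$ be the set of $x\in\widetilde W$ that are shortest in $\mathfrak S_nx$. For such $x$ the weight $x\cdot0$ is dominant.

Let $\mathrm{Gr}=GL_n(\mathbb C((t)))/GL_n(\mathbb C[[t]])$, with base point $L_0$ and Iwahori subgroup $I$. The $I$-orbits are $S_x=Ix^{-1}L_0\cong\mathbb A^{\ell(x)}$ for $x\in{}^fW$. Write $i_x$ for the inclusion of $S_x$. Sheaves have coefficients in $\Bbbk$, and functors are derived.

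Let $n_{y,x}$ and ${}^pn_{y,x}$ be the antispherical Kazhdan–Lusztig and $p$-Kazhdan–Lusztig polynomials. We have $n_{x,x}=1$, and $n_{y,x}\in v\mathbb N[v]$ for $y\neq x$.

**(F1)** [So; RW; AMRW, §7]. The multiplicity of the Weyl character of $y\cdot0$ is $n_{y,x}(1)$ in $T_q(x\cdot0)$, and ${}^pn_{y,x}(1)$ in $T(x\cdot0)$.

**(F2)** [JW, Prop. 4.2; RW, §1.4]. The difference ${}^pn_{y,x}-n_{y,x}$ has nonnegative coefficients. For fixed $x$ it vanishes for all large $p$.

Hence $x\cdot0$ is non-exceptional if and only if ${}^pn_{y,x}=n_{y,x}$ for all $y$.

**(F3)** [AMRW, §7.2]. There is a bounded complex $\mathcal T_x^\bullet$ of parity complexes on $\overline{S_x}$ with the following property. For $S_y\subset\overline{S_x}$, apply $H^*(S_y,i_y^*-)$ or $H^*(S_y,i_y^!-)$ to each term. This gives complexes of vector spaces $\mathrm{St}_y^\bullet$ and $\mathrm{Co}_y^\bullet$, and
$$\sum_k\dim H^{-k}(\mathrm{St}_y^\bullet)\,v^k\;=\;{}^pn_{y,x}\;=\;\sum_k\dim H^{k}(\mathrm{Co}_y^\bullet)\,v^k .$$

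Here $\mathcal T_x^\bullet$ is the indecomposable tilting object in the mixed derived category $K^b(\mathrm{Parity})$ of [AR]. Statement (F3) is the formula for its graded standard and costandard multiplicities. We have used that the mixed functors $i_y^*,i_y^!$ are computed termwise [AR, §2]. For example, on $\mathbb P^1$ the complex is $\Bbbk_{\rm pt}[-1]\to\Bbbk_{\mathbb P^1}[1]\to\Bbbk_{\rm pt}[1]$, in degrees $-1,0,1$.

The references treat the neutral component of $\mathrm{Gr}$ and a regular block. The statements for $\widetilde W$ follow by multiplying by elements of length zero and using the translation principle.

For $a=(a_1\ge\dots\ge a_n)\in\mathbb Z^n$, put $E_a=\bigoplus_i\mathcal O_{\mathbb P^1}(a_i)$. Let $x(a)$ be the shortest element of $\mathfrak S_nt_a\mathfrak S_n$, and put $\lambda(a)=x(a)\cdot0$. Then
$$\lambda(a)+\rho=\text{the decreasing rearrangement of }(pa_1,\ pa_2+1,\ \dots,\ pa_n+n-1),\tag{1}$$
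$$\ell(x(a))=\sum_{a_i>a_j}(a_i-a_j-1)=\dim\operatorname{Ext}^1(E_a,E_a).\tag{2}$$
If $a$ is not constant, then $\operatorname{ht}\lambda(a)\le p(a_1-a_n)$. The opposite sign convention for translations would replace $\lambda(a)$ by its dual weight, which does not affect exceptionality.

## 3. The rank formula

A **datum** is a weakly decreasing sequence $a\in\mathbb Z^n$, cut into consecutive blocks. Each block carries one of three labels.

- *Plain.*
- *Marked by $(r,d)$*, with $r,d\ge1$. This is allowed if the block is $(\alpha^r,\beta_1,\dots,\beta_s)$ with $\alpha-\beta_1>d$. Exponents denote repetition.
- *Dually marked by $(r,d)$.* This is allowed if the block, negated and reversed, has that form.

Let $\mathcal U$ be the open substack of the stack of rank $n$ bundles on $\mathbb P^1$ consisting of the $E_{a'}$ with $a'\le a$ in the dominance order. Let $\pi:Y\to\mathcal U$ classify a bundle $E\in\mathcal U$ together with:

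1. a flag of subsheaves of $E$ whose $j$-th subquotient $G_j$ has rank equal to the length, and degree equal to the sum, of the $j$-th block;
2. for each marked block, a subsheaf $\mathcal K_j\subset G_j$ of rank $r$ and degree $r\alpha-d$;
3. for each dually marked block, such a subsheaf of $G_j^\vee$.

A subsheaf of $E\in\mathcal U$ of rank $k$ has degree at most $a_1+\dots+a_k$. The members of the flag attain this bound, so they are saturated and the $G_j$ are vector bundles.

The map $\pi$ is projective, being an iterated Quot scheme. The stack $Y$ is smooth. Indeed, $\operatorname{Ext}^2$ vanishes on a curve, so the stack of filtered bundles is smooth over the stack of tuples $(G_j)$, and the stacks of pairs $\mathcal K\subset G$ are smooth.

Put $x=x(a)$ and $Z=\overline{S_x}$. Gluing a lattice at $t=0$ to the trivial bundle on $\mathbb P^1\setminus\{0\}$ gives a map $\gamma$ from $Z$ to the stack of bundles. The torus-fixed point $o\in S_x$ maps to $E_a$.

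The image of $\gamma$ lies in $\mathcal U$. To see this, write $z\in Z$ as $g(t^{-1})t^{-a'}L_0$ with $g\in GL_n(\mathbb C[t^{-1}])$, so that $\gamma(z)\cong E_{a'}$. A limit under loop rotation gives $g(0)t^{-a'}L_0\in Z$, whence $a'\le a$.

Set $\mathcal F=\gamma^*\pi_*\Bbbk_Y$. For $S_y\subset Z$, set $Y_y=S_y\times_{\mathcal U}Y$.

**Lemma 3.1.** *Each map $S_y\to\mathcal U$ is smooth. For every complex $\mathcal E$ on $Z$ constructible along the orbits, the canonical map*
$$i_y^!\mathcal E\otimes i_y^*\mathcal F\to i_y^!(\mathcal E\otimes\mathcal F)$$
*is an isomorphism.*

*Proof.* Let $\bar I$ be a finite-dimensional quotient through which $I$ acts on $Z$. For $z\in Z$, the Kodaira–Spencer map of $g\mapsto\gamma(gz)$ is
$$\operatorname{Lie}I\longrightarrow\mathfrak{gl}_n((t))\big/\bigl(\mathfrak{gl}_n[t^{-1}]+\operatorname{End}_{\mathbb C[[t]]}(gz)\bigr).$$
It is onto because $\operatorname{Lie}I+\mathfrak{gl}_n[t^{-1}]=\mathfrak{gl}_n((t))$. This proves the first claim. It also shows that
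$$f:\bar I\times Z\to Z\times\mathcal U,\qquad(g,z)\mapsto(z,\gamma(gz)),$$
is smooth, since source and target are smooth over $Z$ and $f$ is smooth on fibres.

By dévissage, we may take $\mathcal E$ to be the extension by zero of the constant sheaf on an orbit. The action map $\mathrm{act}:\bar I\times Z\to Z$ is smooth and surjective, and
$$\mathrm{act}^*(\mathcal E\otimes\mathcal F)=f^*(\mathcal E\boxtimes\pi_*\Bbbk),\qquad\mathrm{act}^{-1}(S_y)=f^{-1}(S_y\times\mathcal U).$$
Smooth pullback commutes with $!$-restriction. So the pullback of our map under $\mathrm{act}$ is $f^*$ of the Künneth isomorphism $i_y^!\mathcal E\boxtimes\pi_*\Bbbk\cong(i_y\times\mathrm{id})^!(\mathcal E\boxtimes\pi_*\Bbbk)$. ∎

**Lemma 3.2.** *The spaces $H_c^*(Y_y;\Bbbk)$ and $H^*(Y_y;\Bbbk)$ vanish in odd degrees. Their common dimension $\chi_y$ is independent of $p$.*

*Proof.* By Lemma 3.1, $Y_y$ is smooth. It is projective over $S_y$. The product of the diagonal torus and loop rotation acts on both, and a generic cocharacter in a suitable open cone contracts $S_y$ to its fixed point.

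The bundle at that point is a sum of line bundles on which the diagonal torus acts by distinct characters. A fixed subsheaf is therefore a sum of some of these line bundles, each twisted down by a divisor supported on $\{0,\infty\}$. There are finitely many of given degree. The same applies to each $G_j$ and $G_j^\vee$, so $Y_y$ has finitely many fixed points.

All limits under the cocharacter exist by properness. The Białynicki-Birula decomposition thus paves $Y_y$ by affine spaces. This gives the claim for $H_c^*$, and Poincaré duality gives it for $H^*$. ∎

**Theorem 3.3.** *If $p>n$ and $\lambda(a)$ is not exceptional, then*
$$\operatorname{rank}\bigl(H_c^*(Y_x;\Bbbk)\to H^*(Y_x;\Bbbk)\bigr)=\sum_y n_{y,x}(-1)\,\chi_y .$$
*The right side does not depend on $p$.*

*Proof.* For a parity complex $\mathcal E$ on $Z$, put $\Phi(\mathcal E)=H^*(Z,\mathcal E\otimes\mathcal F)$. Filter $Z$ by closed unions of orbits, adding one orbit at a time. Compute $\Phi(\mathcal E)$ first by compactly supported cohomology of the orbits, and then by cohomology with supports in them. The contributions of $S_y$ are respectively
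$$H^*(S_y,i_y^*\mathcal E)\otimes H_c^*(Y_y)\qquad\text{and}\qquad H^*(S_y,i_y^!\mathcal E)\otimes H^*(Y_y).\tag{3}$$
The second expression uses Lemma 3.1.

If $\mathcal E$ is even, or odd, then by Lemma 3.2 all these spaces lie in degrees of one parity. Hence the connecting maps vanish for every parity complex. The additive functor $\Phi$ therefore has two filtrations, with subquotients (3). The open orbit $S_x$ gives a subfunctor in the first and a quotient functor in the second.

Apply $\Phi$ termwise to $\mathcal T_x^\bullet$. We get exact sequences of complexes
$$0\to\mathrm{St}_x^\bullet\otimes H_c^*(Y_x)\to\Phi(\mathcal T_x^\bullet)\to C_-^\bullet\to0,$$
$$0\to C_+^\bullet\to\Phi(\mathcal T_x^\bullet)\to\mathrm{Co}_x^\bullet\otimes H^*(Y_x)\to0 .$$
Here $C_-^\bullet$ is filtered by the $\mathrm{St}_y^\bullet\otimes H_c^*(Y_y)$ with $y\ne x$, and $C_+^\bullet$ by the $\mathrm{Co}_y^\bullet\otimes H^*(Y_y)$ with $y\ne x$. From now on, degrees refer to the index $\bullet$.

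By hypothesis, ${}^pn_{y,x}=n_{y,x}\in v\mathbb N[v]$ for $y\ne x$. By (F3), $C_-^\bullet$ has cohomology only in negative degrees, and $C_+^\bullet$ only in positive degrees. The complex $\mathrm{St}_x^\bullet=\mathrm{Co}_x^\bullet$ has cohomology $\Bbbk$, in degree $0$.

The first sequence shows that $\Phi(\mathcal T_x^\bullet)$ has no cohomology in positive degrees. The second shows that it has none in negative degrees. In degree $0$ they give
$$H_c^*(Y_x)\twoheadrightarrow H^0\bigl(\Phi(\mathcal T_x^\bullet)\bigr)\hookrightarrow H^*(Y_x),$$
and the composite is the natural map. Its rank is therefore the Euler characteristic of $\Phi(\mathcal T_x^\bullet)$. By the first filtration and (F3), this equals $\sum_yn_{y,x}(-1)\chi_y$. ∎

Let $F\subset Y_x$ be the fibre over $o$. We show in §4.1 that it is smooth and connected. Let $N$ be its normal bundle. Call the datum **balanced** if $\operatorname{rk}N=\dim F$, and in that case put
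$$\mathrm{Eu}=\int_Fc_{\rm top}(N^\vee)\in\mathbb Z .$$

**Corollary 3.4.** *Suppose the datum is balanced and $\mathrm{Eu}\ne0$. Then $\lambda(a)$ is exceptional for every prime $p>n$ dividing $\mathrm{Eu}$.*

*Proof.* The contracting action shows that restriction $H^*(Y_x)\to H^*(F)$ is an isomorphism. Dually, so is the Gysin map $H^*(F)\to H_c^*(Y_x)$. The map in Theorem 3.3 thus becomes multiplication by $c_{\rm top}(N)$ on $H^*(F;\Bbbk)$. Its rank is $0$ if $p\mid\mathrm{Eu}$, and $1$ otherwise.

Apply Theorem 3.3 at a very large prime, as (F2) permits. The sum on its right side is then seen to be $1$. So its hypothesis must fail when $p\mid\mathrm{Eu}$. ∎

## 4. The Euler numbers

### 4.1 The fibre and its normal bundle

Write $E_a=\bigoplus_cV_c\otimes\mathcal O(c)$. A subsheaf of maximal degree for its rank has the form
$$\bigoplus_{c'>c}V_{c'}\otimes\mathcal O(c')\ \oplus\ U\otimes\mathcal O(c),\qquad U\subset V_c .$$
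The tangent space to its Quot scheme is $\operatorname{Hom}(U,V_c/U)$, so this Quot scheme is a reduced Grassmannian. Hence the flags in $E_a$ form a product $P$ of partial flag varieties of the $V_c$. Over $P$, each $G_j$ is a sum of tautological subquotients of the $V_c$, tensored with $\mathcal O(c)$.

For a marked block write $G_j=A\oplus B$, where $A=Q\otimes\mathcal O(\alpha)$ has rank $r$. Every line summand of $\mathcal K_j$ has degree at most $\alpha$, and hence at least $\alpha-d>\beta_1$. So $\operatorname{Hom}(\mathcal K_j,B)=0$, and $\mathcal K_j\subset A$ has colength $d$. The relative tangent space $\operatorname{Hom}(\mathcal K_j,G_j/\mathcal K_j)$ equals $\operatorname{Hom}(\mathcal K_j,A/\mathcal K_j)$. Dually marked blocks are treated in the same way, with $G_j^\vee$ in place of $G_j$, here and below.

Thus $F$ is, as a scheme, the fibre product over $P$ of the Quot schemes of length $d$ quotients of the bundles $A$. Each is smooth over $P$, with connected fibres of dimension $rd$. So $F$ is smooth and connected.

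**Lemma 4.1.** *In $K^0(F)$ we have $[N^\vee]=\sum_j[N_j]$, where*

- *$N_j=\operatorname{Ext}^1(G_j,G_j)^\vee$ for a plain block;*
- *$N_j=H^0\bigl((A/\mathcal K_j)\otimes B^\vee(-2)\bigr)$, of rank $sd$, for the other blocks.*

*Proof.* By Lemma 3.1 and (2), $T_oS_x\cong\operatorname{Ext}^1(E_a,E_a)$. The relative tangent complex of $\pi$ has class
$$\sum_{i<j}[R\!\operatorname{Hom}(G_i,G_j)]+\sum_j[R\!\operatorname{Hom}(\mathcal K_j,G_j/\mathcal K_j)],$$
where $\mathcal K_j=0$ for a plain block. On $F$, the $\operatorname{Hom}$ terms add up to $[TF]$. The description of the $G_j$ gives $[\operatorname{Ext}^1(E_a,E_a)]=\sum_{i\le j}[\operatorname{Ext}^1(G_i,G_j)]$. Therefore
$$[N]=\sum_j\bigl([\operatorname{Ext}^1(G_j,G_j)]-[\operatorname{Ext}^1(\mathcal K_j,G_j/\mathcal K_j)]\bigr).$$
For a marked block the summand is
$$[\operatorname{Ext}^1(A,B)]-[\operatorname{Ext}^1(\mathcal K_j,B)]=[\operatorname{Ext}^1(A/\mathcal K_j,B)].$$
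Now apply Serre duality. ∎

Consequently $\mathrm{Eu}=\int_P\prod_jg_j$. Here $g_j=c_{\rm top}(N_j)$ for a plain block. Otherwise $g_j$ is the pushforward of $c_{\rm top}(N_j)$ from the corresponding Quot scheme.

### 4.2 The contribution of a marked block

Let $z$ be the point class of $\mathbb P^1$, and let $\eta_1,\dots,\eta_r$ be the Chern roots of $Q$. The Chern roots of $B^\vee(\alpha-2)$ have the form $\theta_i+m_iz$, where $m_i=\alpha-\beta_i-2$. Put $D=s-r$, and assume $D\ge0$. Define $\phi_k,\psi_k\in H^{2k}(P)$ by expanding at $\xi=\infty$:
$$R(\xi,z):=\frac{\prod_{i=1}^s(\xi+\theta_i+m_iz)}{\prod_{i=1}^r(\xi-\eta_i)}=\sum_{k\ge0}\phi_k\xi^{D-k}+z\sum_{k\ge0}\psi_k\xi^{D-1-k}.$$

**Lemma 4.2.** *If $d=1$, then $g=\psi_D$. If $d=2$, then*
$$2g=\psi_D^2-\sum_{k=0}^{2D}\phi_k\psi_{2D-k}+2\sum_{k=1}^Dk\,\phi_{D+k}\phi_{D-k}.\tag{4}$$

*Proof.* Twist so that $\alpha=0$. On the projective bundle of line quotients of a bundle with Chern roots $\eta_i$, a polynomial $f(\xi)$ in the hyperplane class pushes forward to the coefficient of $\xi^{-1}$ in $f(\xi)/\prod_i(\xi-\eta_i)$. For $d=1$ the Quot scheme is $\mathbb P(Q)\times\mathbb P^1$. So $g$ is the coefficient of $z\xi^{-1}$ in $R$, which is $\psi_D$.

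For $d=2$, pull back to the scheme of chains $\mathcal K\subset\mathcal K'\subset A$ with quotients of length one. It is generically a double cover of the Quot scheme, and it is built in two projective bundle steps. Let $\xi_1,z_1$ and $\xi_2,z_2$ be the classes of these steps.

The bundle $N_j$ acquires the Chern roots $\xi_k+\theta_i+m_iz_k$ for $k=1,2$. The second step is the projectivisation of $\mathcal K'$. Its class is $[Q]-[L]+[L(-\Delta)]$, where $c_1(L)=\xi_1$ and the diagonal $\Delta$ has class $z_1+z_2$. So $2g$ is the coefficient of $z_1z_2\xi_1^{-1}\xi_2^{-1}$ in
$$R(\xi_1,z_1)\,R(\xi_2,z_2)\,\frac{\xi_2-\xi_1}{\xi_2-\xi_1+z_1+z_2},$$
expanded with $|\xi_2|\gg|\xi_1|$. The last factor equals
$$1-(z_1+z_2)\sum_{k\ge0}\xi_1^k\xi_2^{-k-1}+2z_1z_2\sum_{k\ge1}k\,\xi_1^{k-1}\xi_2^{-k-1}.$$
Its three terms give the three terms of (4). ∎

**Padding.** To increase $n$, we may prepend a plain block whose entries all equal $a_1+1$. This changes neither $F$ nor $[N]$.

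**Example 4.3.** The block $(p+2,0)$ marked by $(1,1)$ is balanced, with $\mathrm{Eu}=p$. Padding gives $\tau_n(p)\le p(p+3)$ for all $p>n\geq 2$.

For $k\ge3$, the block $(k,k,1,0)$ marked by $(2,1)$ is balanced, with $\mathrm{Eu}=2k-5$. Taking $k=(p+5)/2$ shows that $(pk-5,pk-5,p-2,0)$ is exceptional. So Andersen's conjecture fails for $SL_4$ at every $p\ge5$.

### 4.3 A quadratic family

On the Grassmannian $\mathbb G=\mathrm{Gr}(2,4)$, let $U$ and $Q$ be the tautological subbundle and quotient. The classes $\sigma=c_2(Q)$ and $\sigma'=c_2(U^\vee)$ form an orthonormal basis of $H^4(\mathbb G)$ for the intersection pairing. Moreover
$$c_1(Q)^2=c_1(U^\vee)^2=\sigma+\sigma'.$$

**Proposition 4.4.** *Let $u,u'\ge1$ and $a=(u+3,0,0\mid0,0,-u'-3)$. Mark the first block, and dually mark the second, by $(1,2)$. This datum is balanced, and $\mathrm{Eu}=\binom{uu'}2$.*

*Proof.* Here $P=\mathbb G$ and $\dim F=\operatorname{rk}N=8$. Put $e_i=c_i(U^\vee)$. For the first block, $D=1$, $\eta_1=0$ and $m_1=m_2=u+1$. Thus
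$$(\phi_0,\phi_1,\phi_2)=(1,e_1,e_2),\qquad(\psi_0,\psi_1,\psi_2)=(u+1)(2,e_1,0).$$
Formula (4) gives $2g_1=u(u+1)e_1^2-2ue_2$, that is, $g_1=\binom{u+1}2\sigma+\binom u2\sigma'$. For the second block $Q$ replaces $U^\vee$, which exchanges $\sigma$ and $\sigma'$. Hence
$$\mathrm{Eu}=\binom{u+1}2\binom{u'}2+\binom u2\binom{u'+1}2=\binom{uu'}2.\qquad∎$$

### 4.4 Matrix products

For $u\ge1$ put
$$M(u)=\begin{pmatrix}9u+3&9u-3\\9u-3&25u-13\end{pmatrix}.$$
Given $u_1,\dots,u_m\ge1$ with $m\ge1$, choose integers $k_0,\dots,k_m$ with $k_{j-1}-k_j=u_j+3$. Consider the datum of rank $6m+6$ with the following blocks, in order:

- the plain block $(k_0+2,k_0,k_0)$;
- for $j=1,\dots,m$, the block $(k_{j-1},k_{j-1},k_j+1,k_j+1,k_j,k_j)$, marked by $(2,2)$;
- the plain block $(k_m,k_m,k_m-2)$.

**Proposition 4.5.** *This datum is balanced, and*
$$\mathrm{Eu}=2^{-m}u_1\cdots u_m\,\bigl(M(u_1)\cdots M(u_m)\bigr)_{21}>0 .$$

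*Proof.* Here $P=\mathbb G_0\times\dots\times\mathbb G_m$, where $\mathbb G_j=\mathrm{Gr}(2,V_{k_j})\cong\mathbb G$. We have $\dim F=4(m+1)+4m$ and $\operatorname{rk}N=2+8m+2$, so the datum is balanced. The first block contributes $c_2(U^\vee)=\sigma'$ on $\mathbb G_0$. The last contributes $c_2(Q)=\sigma$ on $\mathbb G_m$.

The $j$-th marked block contributes a class of codimension $4$ on $\mathbb G_{j-1}\times\mathbb G_j$. Integrating over $\mathbb G_0,\mathbb G_1,\dots$ in turn shows that only its part of bidegree $(2,2)$ matters.

Write $u=u_j$. Let $h_k$ be the complete symmetric functions in the Chern roots of $Q$ on $\mathbb G_{j-1}$, and let $e_k=c_k(U^\vee)$ on $\mathbb G_j$. We have $D=2$, and the numerator of $R$ is
$$(\xi+uz)^2\,(\xi+\theta_3+(u+1)z)\,(\xi+\theta_4+(u+1)z),$$
where $\theta_3,\theta_4$ are the Chern roots of $U^\vee$. Therefore
$$\phi_k=h_k+e_1h_{k-1}+e_2h_{k-2},\qquad\psi_k=(4u+2)h_k+(3u+1)e_1h_{k-1}+2u\,e_2h_{k-2}.$$
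The three terms of (4) have the following parts of bidegree $(2,2)$:
$$\begin{aligned}\psi_2^2&:\quad4u(4u+2)\,h_2e_2+(3u+1)^2h_1^2e_1^2,\\-\textstyle\sum_k\phi_k\psi_{4-k}&:\quad-(3u+1)(2h_2+h_1^2)(2e_2+e_1^2),\\2\phi_3\phi_1+4\phi_4&:\quad2(h_2e_1^2+h_1^2e_2)+4h_2e_2.\end{aligned}$$
On their respective factors, $h_2$ and $e_2$ equal $\sigma'$, while $h_1^2$ and $e_1^2$ equal $\sigma+\sigma'$. The resulting coefficients in $2g$ are
$$\begin{aligned}\sigma\otimes\sigma&:\quad(3u+1)^2-(3u+1)=u(9u+3),\\\sigma\otimes\sigma',\ \sigma'\otimes\sigma&:\quad(3u+1)^2-3(3u+1)+2=u(9u-3),\\\sigma'\otimes\sigma'&:\quad4u(4u+2)+(3u+1)^2-9(3u+1)+8=u(25u-13).\end{aligned}$$
So this part of $g$ has matrix $\frac u2M(u)$ in the orthonormal basis $(\sigma,\sigma')$. Integration over $P$ multiplies these matrices and takes the $(2,1)$ entry. All entries of $M(u)$ are positive, so $\mathrm{Eu}>0$. ∎

## 5. Short products that vanish modulo $p$

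We use the product theorem of Helfgott [He], in the form given in [PS]. *There are absolute constants $c,\delta>0$ such that every generating set $\mathcal B$ of $PSL_2(\mathbb F_p)$, $p\ge5$, satisfies $\mathcal B^3=PSL_2(\mathbb F_p)$ or $|\mathcal B^3|\ge c|\mathcal B|^{1+\delta}$.* The set $\mathcal B$ need not be symmetric.

**Proposition 5.1.** *There are absolute constants $C_1\ge1$ and $p_0$ with the following property. Let $p\ge p_0$ be prime, and let $K$ be an integer with $(\log p)^3\le K\le p^{1/5}$. Then there are $u_1,\dots,u_m\in\{1,\dots,K\}$, with $1\le m\le C_1\log p/\log K$, such that*
$$\bigl(M(u_1)\cdots M(u_m)\bigr)_{21}\equiv0\pmod p .$$

*Proof.* A *word* means a product of matrices $M(u)$ with $1\le u\le K$. Throughout, $p$ is large, and hence so is $K$.

*Step 1: many independent elements.* Write $M(u)=uM_1+M_0=(u+\zeta)M_1$, where $\zeta=M_0M_1^{-1}$. We have $\det M_1=144$ and
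$$\det M(u)=12f(u),\qquad f(u)=12u^2+u-4 .$$
The discriminant of $f$ is $193$. So $\mathbb L=\mathbb Q[\zeta]\cong\mathbb Q(\sqrt{193})$, and the abelian group $\Gamma=\mathbb L^\times/\mathbb Q^\times$ acts simply transitively on $\mathbb P^1(\mathbb Q)$.

Call $u$ *new* if some prime $l\nmid6\cdot193$ divides $f(u)$ but divides no $f(u')$ with $1\le u'<u$. For such $l$, the eigenvalues of $\zeta$ modulo $l$ are distinct and lie in $\mathbb F_l$. So $l$ splits in $\mathbb L$, and exactly one prime above it divides $u+\zeta$. The difference of the two valuations is a homomorphism $\Gamma\to\mathbb Z$. It is nonzero on $u+\zeta$, and zero on $u'+\zeta$ for $1\le u'<u$. Hence the elements $u+\zeta$ with $u$ new are independent in $\Gamma$.

Every prime $l\le K$ with $l\nmid6\cdot193$ and $\left(\frac{193}l\right)=1$ divides some $f(u)$ with $1\le u\le K$. There are $\gg K/\log K$ such primes, by the prime number theorem in progressions. Each $f(u)$ has $O(\log K)$ prime factors. So the number $\nu$ of new $u\le K$ satisfies $\nu\gg K/\log^2K$.

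*Step 2: growth over $\mathbb Q$.* Let $X_j\subset\mathbb P^1(\mathbb Q)$ be the set of images of $[1:0]$ under words of length $j$. Join each point $w\in\mathbb P^1(\mathbb Q)$ to $(u+\zeta)w$, for every new $u\le K$. By Step 1, this graph is a disjoint union of grids $\mathbb Z^\nu$.

Every finite subgraph of it embeds in a hypercube. By the edge-isoperimetric inequality for the hypercube, any $k$ vertices span at most $\frac12k\log_2k$ edges. The set $M_1X_j\cup X_{j+1}$ has at most $2|X_{j+1}|$ vertices and spans at least $\nu|X_j|$ edges. Thus
$$\nu|X_j|\le|X_{j+1}|\log_2(2|X_{j+1}|).\tag{5}$$

Put $J=\lfloor\log p/(5\log K)\rfloor\ge1$. The row sums of $M(u)$ are at most $34K\le K^2$. So words of length at most $J$ have entries in $[0,p^{2/5}]$. For $j\le J$, the points of $X_j$ therefore remain distinct modulo $p$, and in particular $|X_j|\le p+1$.

Since $\log p\le K^{1/3}$, inequality (5) gives $|X_{j+1}|\ge K^{1/2}|X_j|$ for $j<J$. Hence $|X_J|\ge K^{J/2}\ge p^{1/20}$.

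*Step 3: growth modulo $p$.* We have $0<\det M(u)<p$. By Step 2, the words of length $J$ represent at least $p^{1/20}$ elements of $PGL_2(\mathbb F_p)$. At least half of these lie in one coset of $PSL_2(\mathbb F_p)$, and multiplying by one of them moves them into $PSL_2(\mathbb F_p)$.

Let $\mathcal B$ be the set of elements of $PSL_2(\mathbb F_p)$ represented by words of length at most $2J$. Then $|\mathcal B|\ge\frac12p^{1/20}$, and $\mathcal B$ contains $1$, $M(1)^2$ and $M(2)^2$.

We claim that $\mathcal B$ generates. By Dickson's classification, a proper subgroup of order greater than $60$ lies in a Borel subgroup or in the normaliser of a torus. In either case, the squares of its elements have a common fixed point on $\mathbb P^1(\overline{\mathbb F}_p)$. However:

- $M(1)$ has eigenvectors $(1,1),(1,-1)$, with eigenvalues $18,6$;
- $M(2)$ has eigenvectors $(3,5),(5,-3)$, with eigenvalues $46,12$.

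So $M(1)^4$ and $M(2)^4$ have no common fixed point for large $p$, which proves the claim.

All powers of $\mathcal B$ contain $\mathcal B$, so they also generate. An absolutely bounded number $t$ of applications of the product theorem gives $\mathcal B^{3^t}=PSL_2(\mathbb F_p)$. In particular, some nonempty word of length at most $2\cdot3^tJ$ is congruent to a scalar multiple of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Suppose first that $n\ge72C_1$ and $p\ge p_0$. Put
$$K=\bigl\lceil\max\{p^{12C_1/n},(\log p)^3\}\bigr\rceil .$$
After enlarging $p_0$, we have $K\le p^{1/5}$. Proposition 5.1 gives $u_1,\dots,u_m\le K$ with $m\le n/12$ and $m\le C_1\log p$. In particular $6m+6\le n$.

Pad the datum of Proposition 4.5 to rank $n$. Its Euler number is positive and divisible by $p$. By Corollary 3.4, $\lambda(a)$ is exceptional, and
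$$\operatorname{ht}\lambda(a)\le p\bigl(5+m(K+3)\bigr)\ll p^{1+12C_1/n}(\log p)^4 .$$

In the remaining cases $n$ is absolutely bounded, because $n<p$. Take $C$ larger than this bound, and use $\tau_n(p)\le p(p+3)$ from Example 4.3. ∎

**Proof of Theorem B.** The number $\binom{uu'}2$ is nonzero and divisible by $p$. So Proposition 4.4 and Corollary 3.4 apply. By (1),
$$\lambda(a)=\bigl(p(u+3)-5,\ 0,0,0,0,\ 5-p(u'+3)\bigr),$$
which is the stated weight of $SL_6$. Weil's bound for Kloosterman sums gives a solution of $uu'\equiv1\pmod p$ with $2\le u,u'\le p^{3/4+o(1)}$; see [Sh]. ∎

**Proof of Corollary C.** Regard an exceptional weight $\lambda$ as a partition with $\lambda_n=0$. It is $p$-regular, since $p>n$.

Let $\mu$ be a partition of the same size with at most $n$ rows. The multiplicity of the Weyl character of $\mu$ in $T(\lambda)$ is the decomposition number $[S^\mu:D^\lambda]$. The same holds for $T_q(\lambda)$ and the Hecke algebra [Do, Ch. 4]. So the two decomposition numbers differ for some such $\mu$. Since $|\lambda|\le n\operatorname{ht}\lambda$, the second assertion follows from Theorem A.

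The partition in Theorem B has size $p(u+5u'+18)-30$. This is less than $p^2$ for $(u,u')=(\frac{p+1}2,2)$ when $p\ge59$, and for $(u,u')=(18,3)$ when $p=53$. ∎

**Proof of Corollary D.** The weight constructed for Theorem A is $x\cdot0$, with $\ell(x)\le n^2\operatorname{ht}(x\cdot0)/p$. Remove from $x$ its factor of length zero. The antispherical bases are the images of the corresponding bases of the Hecke algebra. Hence the $p$-canonical basis element ${}^p\underline H_x$ differs from the Kazhdan–Lusztig element $\underline H_x$.

Suppose the integral intersection complex of the Schubert variety of $x$ had no $p$-torsion in its stalks or costalks. Its reduction modulo $p$ would then be a parity complex with character $\underline H_x$. This would force ${}^p\underline H_x=\underline H_x$, a contradiction. ∎

## 7. The formula of Hazi, Martin and Parker

Let $\Pi$ be a finite lower Bruhat ideal in the Coxeter group of type $\tilde A_{n-1}$. Work over a field of characteristic $p=0$ or $p>n$. Let $\mathcal E_w$ be the indecomposable parity sheaves on the affine flag variety, and let $A_\Pi$ be the non-equivariant Ext algebra of $\bigoplus_{w\in\Pi}\mathcal E_w$.

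The algebras $A_\Pi$ are the Soergel-theoretic models of the level $n$ generalised blob algebras: Bowman, Cox and Hazi [BCH] identify truncations of the latter with Bott–Samelson endomorphism algebras. For $A_\Pi$, the formula conjectured in [HMP] reads
$$(T(z):\Delta(y))=h^{y,z}(1)\qquad(y,z\in\Pi),\tag{6}$$
where $h^{y,z}$ is the inverse Kazhdan–Lusztig polynomial. We make no claim here about blocks not covered by [BCH].

**Proposition 7.1.** *Formula (6) holds if and only if ${}^p\underline H_w=\underline H_w$ for all $w\in\Pi$. So it always holds in characteristic $0$. In characteristic $p>n$, it fails once $\Pi$ contains all elements of length at most $Cn^2p^{C/n}(\log p)^4$.*

*Proof.* Koszul duality [AMRW, Thm. 1.2] sends parity sheaves to mixed tilting sheaves on the dual flag variety, which has the same Cartan matrix. So $A_\Pi$ is the Ringel dual of the category of mixed perverse sheaves on the corresponding union of Schubert varieties. Ringel reciprocity gives
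$$(T(z):\Delta(y))=[\Delta_y:\mathrm{IC}_z],$$
where multiplicities are summed over Tate twists. By inversion, (6) says that for each $w\in\Pi$, the class of $\mathrm{IC}_w$ modulo Tate twist is the one given by $\underline H_w$.

If ${}^p\underline H_w=\underline H_w$, then $\mathcal E_w$ satisfies the strict support and cosupport conditions, so it equals $\mathrm{IC}_w$. This proves "if".

Conversely, let $w\in\Pi$ be minimal with ${}^p\underline H_w\ne\underline H_w$. Choose a simple reflection $s$ with $ws<w$. Then $\mathcal E_w$ is a summand of a parity complex with character $\underline H_{ws}\underline H_s$. Hence
$${}^p\underline H_w=\underline H_w+\sum_{z<w}m_z\underline H_z,\qquad m_z\in\mathbb N,$$
and $\mathcal E_w$ is perverse.

Choose $z$ with $m_z>0$. Since $\mathrm{IC}_z=\mathcal E_z$, the Hom formula for parity sheaves [JMW] shows that $\operatorname{Hom}(\mathrm{IC}_z,\mathcal E_w)$ and $\operatorname{Hom}(\mathcal E_w,\mathrm{IC}_z)$ both have dimension $m_z$. The object $\mathcal E_w$ is indecomposable and not simple, so its socle lies in its radical. Thus $[\mathcal E_w:\mathrm{IC}_z]\ge2m_z$, whereas (6) would give $m_z$. So (6) fails.

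The last assertion follows from the proof of Corollary D. ∎

## References

[AMRW] P. Achar, S. Makisumi, S. Riche, G. Williamson, *Koszul duality for Kac–Moody groups and characters of tilting modules*, J. Amer. Math. Soc. 32 (2019).

[An] H. H. Andersen, *Filtrations and tilting modules*, Ann. Sci. École Norm. Sup. 30 (1997).

[AR] P. Achar, S. Riche, *Modular perverse sheaves on flag varieties II: Koszul duality and formality*, Duke Math. J. 165 (2016).

[BCH] C. Bowman, A. Cox, A. Hazi, *Path isomorphisms between quiver Hecke and diagrammatic Bott–Samelson endomorphism algebras*, arXiv:2005.02825.

[BG] J. Bourgain, A. Gamburd, *Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$*, Ann. of Math. 167 (2008).

[BH] J. Baine, C. Hone, *The geometry of tilting composition series via Richardson varieties*, arXiv:2601.16937.

[DL] M. Dyer, G. Lusztig, *A study of intersections of Schubert varieties*, arXiv:2307.04646.

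[Do] S. Donkin, *The $q$-Schur algebra*, LMS Lecture Note Series 253, 1998.

[EH] B. Elias, A. Hazi, *Matrix recursion for exotic realizations*, arXiv:2612.14064.

[He] H. Helfgott, *Growth and generation in $SL_2(\mathbb Z/p\mathbb Z)$*, Ann. of Math. 167 (2008).

[HMP] A. Hazi, P. Martin, A. Parker, *Indecomposable tilting modules for the blob algebra*, arXiv:1809.10612.

[Ja] G. James, *The decomposition matrices of $GL_n(q)$ for $n\le10$*, Proc. London Math. Soc. 60 (1990).

[JMW] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. 27 (2014).

[JW] L. T. Jensen, G. Williamson, *The $p$-canonical basis for Hecke algebras*, arXiv:1510.01556.

[PS] L. Pyber, E. Szabó, *Growth in finite simple groups of Lie type*, J. Amer. Math. Soc. 29 (2016).

[RW] S. Riche, G. Williamson, *Tilting modules and the $p$-canonical basis*, Astérisque 397 (2018).

[Sh] I. Shparlinski, *Modular hyperbolas*, Jpn. J. Math. 7 (2012).

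[So] W. Soergel, *Kazhdan–Lusztig polynomials and a combinatoric for tilting modules*, Represent. Theory 1 (1997); *Character formulas for tilting modules over Kac–Moody algebras*, Represent. Theory 2 (1998).

[Sp] L. Speyer, *The minimal counterexample to James's conjecture*, arXiv:2601.08218.

[Wi] G. Williamson, *Schubert calculus and torsion explosion*, with a joint appendix with A. Kontorovich and P. McNamara, J. Amer. Math. Soc. 30 (2017).

[Yu] Z. Yun, *Weights of mixed tilting sheaves and geometric Ringel duality*, arXiv:0805.1495.
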